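\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{utheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{construction}[lemma]{Construction}

\newcommand{\Deg}{\operatorname{Deg}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}

\begin{document}

\title[Degrees of compressions]{The degrees of multivalued compressions of
Severi--Brauer varieties of composite index}
\author{Claude}
\date{Autonomous unpublished manuscript}

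\begin{abstract}
For the generic symbol algebra of degree $n=p^aq^b$ or $n=2p^aq^b$ in
characteristic zero, and for every $d$, we find all degrees of multivalued maps
from the Severi--Brauer variety to a closed subset of dimension at most $d$.
They form the semigroup generated by an explicit set of divisors of $n$. In
general this semigroup is not described by divisibility conditions.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field of characteristic $0$ containing a primitive $n$th root of
unity. Let $X$ be the Severi--Brauer variety of the symbol algebra
$A_n=(s,t)_n$ over $K=k(s,t)$. The aim of this paper is to decide for which
$e$ and $d$ there is an $e$-valued rational map from $X$ to a closed subset
$Y\subseteq X$ of dimension at most $d$. By such a map we mean an effective
zero-cycle of degree $e$ on $Y_{K(X)}$. For fixed $d$ the possible $e$ form an
additive semigroup $\Deg_d(A_n)$.

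This is the problem of accessory irrationalities for canonical dimension. See
\cite{FKW} for the classical problem, and \cite{Shukla} for accessory
extensions of bounded degree in the case of finite groups. The least $d$ with
$1\in\Deg_d(A_n)$ is the canonical dimension of $X$. Colliot-Th\'el\`ene,
Karpenko and Merkurjev \cite{CKM} conjectured that the canonical dimension of
a Severi--Brauer variety of index $n=\prod p_i^{a_i}$ is
\[
\delta(n)=\sum_i\,(p_i^{a_i}-1).
\]
For prime powers this follows from work of Karpenko \cite{Kar00}, see
\cite[Theorem 11.4]{BR}. For $n=6$ in characteristic zero it is proved in
\cite{CKM}, using the classification of rational surfaces.

The theory of canonical $p$-dimension \cite{KM} tells us which primes divide
every element of $\Deg_d(A_n)$. Information of this kind stops being useful
once the semigroup contains two coprime integers. For instance
$\Deg_5(A_{15})$ contains $3$ and $5$, so no divisibility condition can decide
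whether it contains $1$, $2$, $4$ or $7$. We will see that it contains none of
them.

To go beyond divisibility we degenerate the zero-cycle, keeping it effective,
and treat its pieces one at a time. The degeneration takes place in
characteristic $p$, where $p$ divides $n$. There the limit of $Y$ can be made
invariant under a unipotent group, whose orbits account for the prime $p$. A
second prime is detected by Euler characteristics of twisted sheaves.

The paper is arranged as follows. Section 2 introduces the semigroups and their
behaviour under specialization. Section 3 gives the divisibility that comes
from twisted sheaves. Section 4 constructs invariant limits. These are applied
to a unipotent group in Section 5 and to the Klein four-group in Section 6.
The final result (Theorem \ref{t:main}) reads:

\begin{utheorem}
Suppose that $n=p^aq^b$ or $n=2p^aq^b$, where $p,q$ are primes and
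$a,b\ge0$. For every $d\ge 0$, the semigroup $\Deg_d(A_n)$ is generated by the
divisors $e$ of $n$ with $\delta(n/e)\le d$.
\end{utheorem}

This solves the problem completely in the degrees listed, and degree one gives
the conjectured canonical dimension for these algebras. It falls short of the
conjecture of \cite{CKM} itself. We do not treat arbitrary algebras, and for
other $n$ we prove only the restriction in Theorem \ref{t:general}.

\section*{Notation and Conventions}

\begin{itemize}
\item $\NN=\{0,1,2,\dots\}$. All semigroups are additive and contain $0$.
\item $m_\ell$ the largest power of the prime $\ell$ dividing $m$, so that
$\delta(m)=\sum_\ell(m_\ell-1)$.
\item $\Sigma(n,d)$ the semigroup generated by the divisors $e$ of $n$ with
$\delta(n/e)\le d$. In particular $\Sigma(n,-1)=\{0\}$.
\item $\kappa^s\subseteq\bar\kappa$ separable and algebraic closures of a
field $\kappa$.
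\item A Brauer class over $K$ is \emph{cyclic of degree $n$} if it is the class
of a cyclic algebra $(\chi,b)$ with $\chi\in{\rm H}^1(K,\ZZ/n)$ and
$b\in K^\times$. A sum of cyclic classes of coprime degrees $m,m'$ is cyclic
of degree $mm'$.
\end{itemize}

\section{Semigroups of degrees}

We begin by recalling specialization of zero-cycles. Let $R$ be a discrete
valuation ring and $\mathcal Y$ a projective $R$-scheme. The closure of a
closed point of the generic fibre is finite and free over $R$. Taking its
special fibre, and extending linearly, we attach to an effective zero-cycle on
the generic fibre an effective zero-cycle of the same degree on the special
fibre. This commutes with automorphisms of the pair $(R,\mathcal Y)$.

Let $\alpha\in\Br(K)$. A \emph{model} for $\alpha$ is a product $X$ of
Severi--Brauer varieties over $K$ such that a field $F/K$ splits $\alpha$ if
and only if $X(F)\neq\emptyset$.

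\begin{definition}
We write $\Deg_d(\alpha)$ for the set of degrees of effective zero-cycles on
$Y_{K(X)}$, where $Y$ runs over the closed subsets of $X$ of dimension at most
$d$. We put $\Deg_{-1}(\alpha)=\{0\}$.
\end{definition}

Taking unions of subsets shows that $\Deg_d(\alpha)$ is a semigroup.

\begin{lemma}\label{l:basic}
Let $X$ be a model for $\alpha$.
\begin{enumerate}
\item Let $Y$ be a projective $K$-scheme such that $Y_{K(X)}$ has an effective
zero-cycle of degree $e$. Then so does $Y_F$, for every splitting field $F$ of
$\alpha$.
\item The semigroup $\Deg_d(\alpha)$ does not depend on the model.
\item For every field extension $K'/K$ we have
$\Deg_d(\alpha)\subseteq\Deg_d(\alpha_{K'})$.
\item Let $\mathcal A$ be an Azumaya algebra over a discrete valuation ring
with fraction field $K$ and residue field $\kappa$. Then
$\Deg_d(\mathcal A_K)\subseteq\Deg_d(\mathcal A_\kappa)$.
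\end{enumerate}
\end{lemma}

\begin{proof}
(1) Extend scalars to $F(X)$. This field is purely transcendental over $F$, so
we may specialize one variable at a time.

(2) Let $X'$ be a second model. Consider a closed point of $Y_{K(X)}$ of degree
$e$, lying over the point $y\in Y$. The field $K(y)$ splits $\alpha$, so $X'$
has a $K(y)$-point. The closure $Y'$ of its image has dimension at most
$\dim Y$, and $Y'_{K(X)}$ has an effective zero-cycle of degree $e$. By (1) so
does $Y'_{K(X')}$. Now exchange $X$ and $X'$.

(3) Extend scalars from $K(X)$ to $K'(X)$.

(4) Let $\mathcal X$ be the Severi--Brauer scheme of $\mathcal A$, and let
$\mathcal Y$ be the closure in it of $Y\subseteq\mathcal X_K$. By flatness
$\dim\mathcal Y_\kappa\le\dim Y$. The local ring $R'$ of $\mathcal X$ at the
generic point of $\mathcal X_\kappa$ is a discrete valuation ring with fraction
field $K(\mathcal X_K)$ and residue field $\kappa(\mathcal X_\kappa)$.
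Specialize the zero-cycle on $\mathcal Y_{R'}$.
\end{proof}

One half of the main theorem comes from subfields of $A_n$.

\begin{proposition}\label{p:exist}
For every $n$ and $d$ we have $\Sigma(n,d)\subseteq\Deg_d(A_n)$.
\end{proposition}

\begin{proof}
Let $e$ divide $n$ and put $K'=K(s^{1/e})$. Over $K'$ the algebra $A_n$ is
Brauer equivalent to an algebra of degree $n/e$. By primary decomposition it
has a model $X_e$ over $K'$ of dimension $\delta(n/e)$. The field $K'(X)$ has
degree $e$ over $K(X)$, and $X_e$ has a point over it. The residue field
$F_0\subseteq K'(X)$ of this point splits $A_n$ and has transcendence degree at
most $\delta(n/e)$ over $K$. Take for $Y$ the closure of the image of an
$F_0$-point of $X$.
\end{proof}

For the other half we may replace $A_n$ by any convenient cyclic class.

\begin{proposition}\label{p:compare}
Let $\alpha$ be a cyclic class of degree $n$ over a field $F$ that contains
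either $k$ or $\Fpbar$. Then $\Deg_d(A_n)\subseteq\Deg_d(\alpha)$.
\end{proposition}

\begin{proof}
Suppose that $F\supseteq k$. By Kummer theory $\alpha=(a,b)_n$ with
$a,b\in F^\times$. Extend scalars to $F(s,t)$, and specialize $s$ to $a$ and
then $t$ to $b$. Parts (3) and (4) of Lemma \ref{l:basic} give the inclusion.

Suppose that $F\supseteq\Fpbar$, and let $e\in\Deg_d(A_n)$. The subset and the
zero-cycle in question are defined over a finitely generated subfield of $k$,
so we may assume that $k$ is finitely generated. A regular system of parameters
at a smooth closed point of a $\mathbb Q$-variety with function field $k$
gives a chain of discrete valuations leading from $k$ to a number field. Extend
them to $k(s,t)$ as Gauss valuations. By Lemma \ref{l:basic}(4) we may assume
that $k$ is a number field.

Embed $k$ in a finite extension of the fraction field of $W(\Fpbar)$. This
extension is defined by an Eisenstein polynomial. A Cohen ring of $F$ contains
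$W(\Fpbar)$. Adjoining to it a root of the same polynomial gives a complete
discrete valuation ring $R$ with residue field $F$, whose fraction field
contains $k$. Write $\alpha=(\chi,b)$. Lift $\chi$ to an \'etale
$\ZZ/n$-torsor over $R$ and $b$ to a unit. The resulting cyclic algebra is an
Azumaya algebra over $R$. Apply the first case to its generic fibre, and then
Lemma \ref{l:basic}(4).
\end{proof}

\section{Twisted sheaves and divisibility}

In this section $\kappa$ is any field, $B$ is a central simple $\kappa$-algebra
whose degree and period both equal $m$, and $X$ is its Severi--Brauer variety.
Degrees of cycles are computed on $X_{\bar\kappa}=\PP^{m-1}$. For $r\ge0$ put
\[
c(r)=\frac{m}{\gcd\bigl(m,\operatorname{lcm}(1,\dots,r+1)\bigr)}.
\]

We use the fact that the index of a Brauer class divides the Euler
characteristic of a twisted sheaf. See \cite{Kar95} for degrees of cycles on
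Severi--Brauer varieties, and \cite[\S7]{DL} for the same device applied to
moduli of bundles.

\begin{lemma}\label{l:degree}
The degree of a cycle of dimension $i\le r$ on $X$ is divisible by $c(r)$.
\end{lemma}

\begin{proof}
Let $D_j$ be the division algebra Brauer equivalent to $B^{\otimes j}$, and let
$d_j$ be its degree. There is a vector bundle $\cJ_j$ on $X$, with an action of
$D_j$ or its opposite, which becomes $\cO(j)^{\oplus d_j}$ over $\bar\kappa$.

Let $W\subseteq X$ be an integral subscheme of dimension $i$, and let $P$ be
the Hilbert polynomial of $W_{\bar\kappa}$. The cohomology groups of
$\cJ_j|_W$ are vector spaces over a division algebra of dimension $d_j^2$.
Hence $d_j^2$ divides $\chi(W,\cJ_j)=d_jP(j)$. So $P(j)$ is divisible by $d_j$,
and therefore by the period $m/\gcd(m,j)$ of $D_j$. In particular $c(r)$
divides $P(1),\dots,P(i+1)$. Finally
\[
\deg W=\sum_{l=0}^{i}(-1)^{i-l}\binom{i}{l}P(l+1).\qedhere
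\]
\end{proof}

The next argument is a variant of Karpenko's proof of incompressibility
\cite{Kar00}.

\begin{proposition}\label{p:tame}
Let $f\in\Deg_r(B)$ and put $m'=m/\gcd(m,f)$. Then $m'_\ell-1\le r$ for every
prime $\ell$.
\end{proposition}

\begin{proof}
Take a zero-cycle of degree $f$ on $Y_{\kappa(X)}$ with $\dim Y\le r$. Its
closure is a cycle $Z$ of dimension $m-1$ on $X\times Y$. Let $\eta_1,\eta_2$
be the two hyperplane classes on $(X\times X)_{\bar\kappa}$. The line bundle
$\cO(1,-1)$ is defined over $\kappa$, because the Brauer obstructions of its
two factors cancel. Let $\xi$ be its first Chern class. Then
\[
f=\deg(\eta_1^{m-1}\cdot Z)=\deg\bigl((\eta_2+\xi)^{m-1}\cdot Z\bigr)
=\sum_{i=0}^{m-1}\binom{m-1}{i}\deg\pr_{2*}(\xi^{m-1-i}\cdot Z).
\]
The $i$th push-forward is the class of an $i$-dimensional cycle on $Y$ defined
over $\kappa$. It vanishes for $i>r$, and its degree is divisible by $c(r)$ for
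$i\le r$. So $c(r)$ divides $f$. It also divides $m$, and therefore $m'$
divides $\operatorname{lcm}(1,\dots,r+1)$.
\end{proof}

\section{Invariant limits}

The following construction is a form of Borel's fixed point theorem. It is
close to the going down argument of Koll\'ar and Szab\'o \cite[Appendix]{RY}.

\begin{construction}\label{c:limit}
Let $W$ be a projective variety over $\kappa$, and write
$\kappa(h)=\kappa(h_1,\dots,h_M)$. Let $Y\subseteq W_{\kappa(h)}$ be closed. Let
$R$ be the valuation ring of the place $h_M=\infty$, with residue field
$\kappa(h_1,\dots,h_{M-1})$. Replace $Y$ by the special fibre of its closure in
$W_R$. Repeat this with $h_{M-1},\dots,h_1$. We obtain a closed subset
$Y_0\subseteq W$, the \emph{limit} of $Y$, with $\dim Y_0\le\dim Y$.

Let $E/\kappa$ be a field extension. Specializing along the corresponding
places of $E(h)$, we turn an effective zero-cycle on $Y_{E(h)}$ into an
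effective zero-cycle of the same degree on $(Y_0)_E$, also called its limit.
\end{construction}

Call an automorphism of $\kappa^s(h)$ over $\kappa^s$ \emph{triangular} if it
has the form
\[
h_i\longmapsto c_ih_i+r_i,\qquad c_i\in(\kappa^s)^\times,\quad
r_i\in\kappa^s[h_1,\dots,h_{i-1}].
\]

\begin{lemma}\label{l:limit}
Let a group $\Gamma$ act on $W_{\kappa^s}$ over $\kappa^s$, and on
$\kappa^s(h)$ by triangular automorphisms. Suppose that $Y_{\kappa^s(h)}$ is
stable under the diagonal action.
\begin{enumerate}
\item The subset $(Y_0)_{\kappa^s}$ is $\Gamma$-stable.
\item Suppose that both actions are defined over $\kappa$, and that $\Gamma$
also acts on $E$ over $\kappa$. Then the limit of a $\Gamma$-invariant
zero-cycle on $Y_{E(h)}$ is $\Gamma$-invariant.
\end{enumerate}
\end{lemma}

\begin{proof}
Closure commutes with flat base change, so in (1) we may take
$\kappa=\kappa^s$. A triangular automorphism preserves the place $h_M=\infty$,
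and it induces a triangular automorphism of the residue field. So the closure
of $Y$ and its special fibre are stable, and invariant cycles specialize to
invariant cycles. Induct on $M$.
\end{proof}

\section{A unipotent group in characteristic $p$}

Let $n>1$ be arbitrary and let $p$ be a prime dividing $n$. Write $n=Nm$ with
$N=n_p$. Put
\[
\kappa=\Fpbar(b,s,t),\qquad L=\kappa(b^{1/N}).
\]
The algebra $B=(s,t)_m$ over $\kappa$ has period $m$, as one sees from its
residue at $t=0$. Let $X'$ be its Severi--Brauer variety. Let $P$ be the
projective space of lines in the $\kappa$-vector space $L$. The group
\[
U=(\mathrm R_{L/\kappa}\gm)/\gm
\]
acts on $P$ by multiplication. Groups of this kind were studied by Oesterl\'e
\cite{Oes}. Since $L\otimes\bar\kappa\cong\bar\kappa[\epsilon]/(\epsilon^N)$,
the group $U$ is smooth, connected and unipotent. Its small orbits can be
reached only over extensions whose degree is highly divisible by $p$.

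\begin{lemma}\label{l:orbit}
Let $E/\kappa$ be a separable field extension, $E'/E$ a finite extension of
degree $f$, and $\tau\in P(E')$. Then the $U$-orbit of $\tau$ has dimension at
least $N/\gcd(N,f)-1$.
\end{lemma}

\begin{proof}
Represent $\tau$ by a nonzero element of $\Lambda=L\otimes_\kappa E'$. Units
are dense in $\Lambda$, so the orbit is dense in the projective space of the
ideal $\Lambda\tau$. The ring $\Lambda$ is local, with residue field the
compositum $LE'$. Hence $\dim_{E'}\Lambda\tau\ge[LE':E']$.

As $E/\kappa$ is separable, $[LE:E]=N$. So $N$ divides
$[LE':E]=f\cdot[LE':E']$, which gives $[LE':E']\ge N/\gcd(N,f)$.
\end{proof}

\begin{construction}\label{c:algebra}
Being unipotent, $U$ embeds over $\kappa$ in a group $H$ of upper unitriangular
matrices \cite[Theorem 14.5]{Milne}. Order the matrix entries $h_{ij}$, $i<j$,
so that $j-i$ is nondecreasing. Then $\kappa(H)=\kappa(h)$. Right translation
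by $\gamma\in H(\kappa^s)$ is triangular, since
\[
(h\gamma)_{ij}=h_{ij}+\sum_{i<l<j}h_{il}\gamma_{lj}+\gamma_{ij}.
\]

Put $F=\kappa(H/U)\subseteq\kappa(h)$. Let $X_0$ be the twist of $P$ by the
generic fibre of the $U$-torsor $H\to H/U$. It is the Severi--Brauer variety of
a twisted form $A_0$ of $\operatorname{End}_\kappa(L)$. The torsor has a
tautological point over $\kappa(h)$, which identifies $(X_0)_{\kappa(h)}$ with
$P_{\kappa(h)}$. Under this identification a closed subset of
$X_0\times X'_F$ becomes a closed subset of $(P\times X')_{\kappa(h)}$. It is
stable under the action
\[
\gamma\cdot(h,x,x')=(h\gamma^{-1},\gamma x,x'),\qquad \gamma\in U(\kappa^s).
\]
\end{construction}

\begin{lemma}\label{l:cyclic}
The class $\alpha=[A_0]+[B_F]$ is cyclic of degree $n$, and $X_0\times X'_F$ is
a model for it.
\end{lemma}

\begin{proof}
The group $U$ centralizes $L$, so $A_0$ contains $L\otimes_\kappa F$. As
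$F/\kappa$ is separable, this is the field $F(b^{1/N})$ of degree $N$. It is a
maximal subfield, so it splits $A_0$. By a theorem of Albert, a class in
characteristic $p$ that is split by a simple purely inseparable extension of
degree $N$ is cyclic of degree $N$ \cite[Chapter VII, Theorems 27 and
28]{Albert}. Both assertions now follow from $\gcd(N,m)=1$.
\end{proof}

\begin{theorem}\label{t:general}
Let $p$ be a prime dividing $n$. Then $\Deg_d(A_n)$ is contained in the
semigroup generated by the divisors $e$ of $n$ such that
\[
\bigl((n/e)_p-1\bigr)+\bigl((n/e)_\ell-1\bigr)\le d
\qquad\text{for every prime }\ell\ne p.
\]
\end{theorem}

\begin{proof}
Let $e_0\in\Deg_d(A_n)$. By Proposition \ref{p:compare} and Lemma
\ref{l:cyclic} we have $e_0\in\Deg_d(\alpha)$. Let $Y\subseteq X_0\times X'_F$
be a corresponding closed subset, of dimension at most $d$. Put
$E=\kappa(X')$. The field $E(h)$ splits $\alpha$. By Lemma \ref{l:basic}(1),
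$Y_{E(h)}$ has an effective zero-cycle of degree $e_0$.

Let $Y_0\subseteq P\times X'$ be the limit of $Y_{\kappa(h)}$. Then
$\dim Y_0\le d$, and $(Y_0)_E$ has an effective zero-cycle of degree $e_0$. By
Construction \ref{c:algebra} and Lemma \ref{l:limit}(1), $Y_0$ is stable under
$U(\kappa^s)$. These points are dense in the smooth group $U$, so $Y_0$ is
stable under $U$.

It now suffices to show that the degree $f$ of any closed point $z$ of
$(Y_0)_E$ is a multiple of one of the stated generators. We claim that
$e=\gcd(n,f)$ is such a generator.

Let $y\in X'$ be the image of $z$, and let $r$ be the dimension of its closure.
Pushing $z$ forward shows that $f\in\Deg_r(B)$. Proposition \ref{p:tame} gives
\[
r\ge (n/e)_\ell-1\qquad\text{for every prime }\ell\neq p.
\]
Let $E'$ be the residue field of $z$, and let $\tau\in P(E')$ be its first
coordinate. The group $U$ acts trivially on $X'$. So the fibre of $Y_0$ over
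$y$, after extension of scalars to $E'$, contains the orbit of $\tau$. By Lemma
\ref{l:orbit} this fibre has dimension at least $(n/e)_p-1$. Therefore
\[
d\ge\dim Y_0\ge r+(n/e)_p-1,
\]
and the claim follows.
\end{proof}

\section{Adding a conic}

A factor of degree two can be added without changing the characteristic. Let
$\kappa$ be a field of characteristic $0$. The Klein four-group
$S=\langle\sigma,\rho\rangle$ acts on $\PP^1$ by
\[
\sigma(u)=-u,\qquad\rho(u)=1/u.
\]
Let $\sigma$ and $\rho$ act on $\kappa(h_1,h_2)$ by changing the sign of $h_1$
and of $h_2$ respectively. The corresponding twist of $\PP^1$ is a conic $C$
over $F=\kappa(h_1^2,h_2^2)$. Let $Q$ be its quaternion algebra.

\begin{proposition}\label{p:conic}
Let $\beta\in\Br(\kappa)$ have odd order. For $d\ge0$ we have
\[
\Deg_d([Q]+\beta_F)\subseteq\Deg_{d-1}(\beta)+2\Deg_d(\beta).
\]
\end{proposition}

\begin{proof}
Let $X'$ be a model for $\beta$ and put $E=\kappa(X')$. Then $C\times X'_F$ is a
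model for $[Q]+\beta_F$. Take a closed subset $Y$ of it of dimension at most
$d$, and an effective zero-cycle on $Y$ over $F(C\times X')$. Extend scalars
from $F$ to $\kappa(h_1,h_2)$ and pass to the limit. By Lemma \ref{l:limit} we
obtain an $S$-stable closed subset $Y_0\subseteq\PP^1\times X'$ of dimension at
most $d$. We also obtain an $S$-invariant effective zero-cycle $z$ on
$(Y_0)_{E(u)}$, of the same degree as before. Here $S$ acts both on $Y_0$ and
on the field $E(u)$.

Put $D=\{0,\infty\}\times X'$. Write $z=z_1+z_2$, where $z_1$ is supported on
$D$ and $z_2$ on its complement. The element $\rho$ exchanges the parts of
$z_1$ over $0$ and over $\infty$, so they have the same degree. Specializing
one of them at $u=0$ shows that $\deg z_1\in2\Deg_d(\beta)$.

The cycle $z_2$ is $\sigma$-invariant and is supported on the closure $Y_1$ of
$Y_0\setminus D$. No component of $Y_1$ lies in $D$, so
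$\dim(Y_1\cap D)\le d-1$. The place $u=0$ of $E(u)$ is preserved by $\sigma$,
which acts trivially on its residue field $E$. So $z_2$ specializes to a
$\sigma$-invariant effective zero-cycle on $(Y_1)_E$. The part of this cycle on
$D$ has degree in $\Deg_{d-1}(\beta)$.

The remaining part lies on $(\gm\times X')_E$, where $\sigma$ acts freely. It
is therefore pulled back from an effective zero-cycle of half its degree on the
quotient by $\sigma$. The push-forward of the latter cycle to $X'_E$ is
supported on the image of $Y_1$, which has dimension at most $d$. So the
remaining part has degree in $2\Deg_d(\beta)$.
\end{proof}

\section{The generic symbol algebra}

\begin{theorem}\label{t:main}
Suppose that $n=p^aq^b$ or $n=2p^aq^b$, where $p,q$ are primes and
$a,b\ge0$. Then for every $d\ge0$,
\[
\Deg_d(A_n)=\Sigma(n,d).
\]
\end{theorem}

\begin{proof}
Proposition \ref{p:exist} gives one inclusion, and the case $n=1$ is trivial.
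Suppose that $n$ has one or two prime divisors. Then the condition in Theorem
\ref{t:general} says exactly that $\delta(n/e)\le d$, which gives the other
inclusion.

In the remaining case $n=2m$, where $m$ is odd and has two prime divisors.
Apply Section 6 with $\kappa=k(s,t)$ and $\beta=[A_m]$. The class
$[Q]+\beta_F$ is cyclic of degree $n$. Propositions \ref{p:compare} and
\ref{p:conic}, and the case already proved, give
\[
\Deg_d(A_n)\subseteq\Sigma(m,d-1)+2\Sigma(m,d).
\]
For a divisor $e$ of $m$ we have $\delta(n/e)=\delta(m/e)+1$ and
$\delta(n/2e)=\delta(m/e)$. So the right hand side is $\Sigma(n,d)$.
\end{proof}

\begin{example}
For $n=15$ the theorem gives
\[
\Deg_d(A_{15})=
\begin{cases}
15\NN & d=0,1,\\
5\NN & d=2,3,\\
3\NN+5\NN=\NN\setminus\{1,2,4,7\} & d=4,5,\\
\NN & d\ge6.
\end{cases}
\]
More generally, let $n=p^aq^b$ with $p\ne q$ and $a,b\ge1$. An $e$-valued
compression below dimension $\delta(n)$ exists if and only if
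$e\in p\NN+q\NN$. The largest degree for which none exists is $pq-p-q$.
\end{example}

\begin{remark}
The proof of Theorem \ref{t:general} leaves the prime-to-$p$ part of the algebra
in characteristic $p$, where Section 5 cannot be repeated for another prime.
This is why the method does not determine $\Deg_d(A_n)$ for $n=60$ or $n=105$.
\end{remark}

\end{document}
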